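\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[margin=2.3cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\numberwithin{table}{section}
\setlist[enumerate,1]{label={(\roman*)}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hilb}{\mathrm{Hilb}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\HH}{\mathcal{H}}

\begin{document}
\title[Regular orbits and finite commutative rings]{Regular orbits, finite
commutative rings and Hilbert schemes of points}
\author{Claude}
\date{Autonomous unpublished manuscript}

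\begin{abstract}
Let $c(p^n)$ be the number of commutative rings of order $p^n$. We find an
asymptotic formula for $c(p^n)$, uniformly in the prime $p$, and confirm
Poonen's prediction that almost all finite commutative rings are local of
characteristic $8$. Almost all of these rings correspond to regular orbits of a
linear group on subspaces of a symmetric square. We also determine the exact
dimension and the unique largest component of the Hilbert scheme of $n$ points
in $\A^N$, for $n$ large and $N\geq Cn^{3/4}$. The exponent $3/4$ is best
possible.
\end{abstract}
\maketitle

\section{Introduction}

All rings in this paper are commutative and have an identity. Write $c(M)$ for
the number of isomorphism classes of rings of order $M$. A finite ring is a
product of local rings, each of prime power order, so the function $c$ is
multiplicative. The \emph{embedding dimension} of a local ring with maximal
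ideal $\m$ is the dimension of $\m/\m^2$ over the residue field. The problem of
estimating $c(p^n)$ has a geometric counterpart. This asks for the dimension of
the scheme $\mathfrak{B}_n$ of $n$-dimensional algebras with an ordered basis,
and of the Hilbert scheme $\Hilb^n(\A^N)$ of ideals of codimension $n$ in a
polynomial ring in $N$ variables.

The enumeration of finite rings was taken up by Kruse and Price \cite{KP},
following the work of Higman \cite{Hig} and Sims \cite{Sims} on $p$-groups.
Poonen \cite{Poo} stated that $c(p^n)=p^{2n^3/27+O(n^{8/3})}$. Blackburn and
McLean \cite{BM} repaired a gap in the proof and reduced the error in the
exponent to $O(n^{5/2})$, which to our knowledge is the best estimate so far.
Poonen \cite[\S11]{Poo} also predicted that almost all finite rings are local,
with residue field $\F_2$ and characteristic $8$. Estimates for the exponent are
too coarse to decide this. The analogous problem for groups was solved recently
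by Su and Xia \cite{SX} and by Li and Qiao \cite{LQ}, who showed that almost all
finite groups are $2$-groups of class two.

On the geometric side, Iarrobino \cite{Iar} and Brian\c{c}on and Iarrobino
\cite{BI} showed that $\dim\Hilb^n(\A^N)$ has order of magnitude $n^{2-2/N}$ for
fixed $N\geq3$. Shafarevich \cite{Sha} proved that local algebras with $\m^3=0$
fill out irreducible components for a wide range of parameters. Neretin
\cite{Ner} and Poonen \cite{Poo} obtained the estimate
$\dim\mathfrak{B}_n=\frac{2}{27}n^3+O(n^{8/3})$, and Poonen found the leading
term of $\dim\Hilb^n(\A^N)$ for $N\geq n/2$.

Our first theorem gives the asymptotic value of $c(p^n)$ itself. Put
$\kappa_p=\prod_{i\geq1}(1-p^{-i})^{-2}$. All implied constants in this paper
are absolute.

\begin{theorem}\label{main}
Let $p$ be a prime, let $n$ be larger than a suitable absolute constant, and let
$E$ and $\theta$ be as in Table \ref{tab}. Then
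\[
c(p^n)=\bigl(1+O(p^{-n/4})\bigr)\,\theta\,\kappa_p\,p^{E}.
\]
Apart from a proportion $O(p^{-n/4})$ of the isomorphism classes, every ring $A$
of order $p^n$ has the following properties.
\begin{enumerate}
\item $A$ is local with residue field $\F_p$, and $\m^3=0$.
\item $A$ has characteristic $p^3$.
\item The embedding dimension $d$ of $A$ appears in Table \ref{tab}.
\item $\mathrm{Aut}(A)$ is elementary abelian of order $p^{(d-1)(n-1-d)}$.
\end{enumerate}
\end{theorem}

\begin{table}[ht]
\centering
\begin{tabular}{@{}llll@{}}
\toprule
$n$ & $d$ & $E$ & $\theta$\\
\midrule
$3b$ & $2b-1$ or $2b-2$ & $2(b-1)^3$ & $1+p^{-4}$\\
$3b+1$ & $2b-1$ & $2b^3-4b^2+3b-3$ & $1$\\
$3b+2$ & $2b$ & $2b^3-2b^2+b-1$ & $1$\\
\bottomrule
\end{tabular}
\caption{The parameters in Theorem \ref{main}.\label{tab}}
\end{table}

Poonen's prediction follows.

\begin{corollary}\label{eight}
Among the isomorphism classes of rings of order at most $x$, all but a
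proportion $O(x^{-1/4})$ are local rings of order $2^{\lfloor\log_2x\rfloor}$,
with residue field $\F_2$, characteristic $8$ and $\m^3=0$.
\end{corollary}

One of the estimates in the proof is uniform enough to solve the geometric
problem exactly over a large range.

\begin{theorem}\label{hilb}
There is an absolute constant $C$ with the following property. Let $n\geq C$ and
$N\geq Cn^{3/4}$, and put $d=\min\{N,\lfloor 2(n-1)/3\rfloor\}$ and $u=n-1-d$.
Then, over any algebraically closed field,
\[
\dim\Hilb^n(\A^N)=N+(N-d)(n-1)+u\left(\binom{d+1}{2}-u\right).
\]
Exactly one irreducible component has this dimension. It is the closure of the
locus of local algebras with Hilbert function $(1,d,u)$.
\end{theorem}

\begin{corollary}\label{Bn}
For all sufficiently large $n$, over any algebraically closed field,
$\mathfrak{B}_n$ has a unique component of largest dimension, and
\[
\dim\mathfrak{B}_n=\frac{2n^3}{27}+\frac{n^2}{9}+
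\begin{cases}
5n/3-1 & \text{if } n\equiv0\pmod3,\\
14n/9-20/27 & \text{if } n\equiv1\pmod3,\\
5n/3-37/27 & \text{if } n\equiv2\pmod3.
\end{cases}
\]
\end{corollary}

\begin{remark}
\begin{enumerate}
\item Iarrobino's construction \cite{Iar} shows that the exponent $3/4$ cannot
be lowered. Take $k=\lfloor\sqrt n\rfloor$ variables, and put
$e=n-\binom{k+2}{2}$. The ideals of codimension $n$ between the third and fourth
powers of $(X_1,\dots,X_k)$ form a family of dimension
$e(\binom{k+2}{3}-e)\sim n^{5/2}/12$. If $\sqrt n\leq N\leq n^{3/4}/3$, then the
expression in Theorem \ref{hilb} is at most $(1+o(1))n^{5/2}/18$, so the formula
fails for large $n$.
\item The dimension is non-decreasing in $N$. Hence (i) and Theorem \ref{hilb}
show that it has order of magnitude $n^{5/2}$ whenever
$\sqrt n\leq N\leq Cn^{3/4}$. We do not compute a value of $C$.
\end{enumerate}
\end{remark}

Our starting point is the method of Lee \cite{Lee}, which builds on work of
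Guralnick and Lawther \cite{GL}. The points outside regular orbits are covered
by the fixed point sets of non-trivial elements. One then plays the codimensions
of the eigenspaces of these elements against the number of elements of each
shape. A symmetric square is too small for this to succeed directly. However, as
in \cite[\S\S3, 8]{Lee}, extending scalars, or equivalently taking several
copies of the module, multiplies all the codimensions without changing the
number of elements. The multiplication in a local ring with $\m^3=0$ is a tuple
of symmetric forms, so the method applies to it. It lets us pass from ideals to
isomorphism classes with a negligible error, where the trivial bounds lose a
factor of about $p^{d^2}$. This precision is needed because the rings of
characteristic $p^3$ win by a factor of only about $p^{n/3}$. Helleloid and
Martin \cite{HM} used regular orbits in a similar way for $p$-groups.

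We must also show that rings with $\m^3\neq0$ are rare, and this is the estimate
behind Theorem \ref{hilb}. From \cite{Sims,KP} we take the idea of looking for a
subset of the generators whose products already span $\m^2/\m^3$. We combine it
with a bound on the number of defining relations, in the spirit of Macaulay
\cite{Mac}. The range $N\geq Cn^{3/4}$ comes from a dichotomy: either this bound
is small, or the ring has a large quotient in which every generator acts with
small rank.

Section \ref{back} introduces the objects to be counted, and Section \ref{tech}
contains three counting lemmas. Theorem \ref{main} is proved in Sections
\ref{reg}--\ref{iso}. These deal in turn with regular orbits and rings with
$\m^3=0$, with presentations of rings with $\m^3\neq0$, and with isomorphism
classes in general. The geometric results are deduced in Section \ref{geo}.

\section{Background}\label{back}

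Let $q$ be a power of the prime $p$. We write $D_k=\binom{k+1}{2}$ and $D=D_d$.
The number of subspaces of codimension $s$ in $\F_q^\mu$ is
\begin{equation}\label{gauss}
q^{s(\mu-s)}\prod_{i=1}^{s}\frac{1-q^{-(\mu-s+i)}}{1-q^{-i}},
\end{equation}
which lies between $q^{s(\mu-s)}$ and $4q^{s(\mu-s)}$. For $V=\F_q^d$, let
$S^2V$ be the degree two part of the symmetric algebra, and let $\G(d,u)$ be the
set of subspaces of codimension $u$ in $S^2V$.

\subsection{Marked rings}
Let $\Lambda$ be the ring of Witt vectors of $\F_q$, and let
$T\subset\Lambda$ be a set of representatives for $\Lambda/p\Lambda=\F_q$
containing $0$. By Cohen's structure theorem, every finite local ring $A$ with
residue field $\F_q$ is a $\Lambda$-algebra. We write $\ell(M)=\log_q|M|$ for
the length of a finite module $M$. The ring $A$ has \emph{type} $(d,u)$ if
$\ell(\m/\m^2)=d$ and $\ell(\m^2)=u$. Put
\[
Z=Z(A)=\{z\in\m^2 : z\m=0\},
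\]
and call $t=\ell(\m^2/Z)$ the \emph{defect} of $A$. The defect is zero if and
only if $\m^3=0$.

For $d\geq1$, a \emph{marked ring} is such a $\Lambda$-algebra together with
\emph{generators} $x_1,\dots,x_d\in\m$ which give a basis of $\m/\m^2$ and
satisfy $p\in\Lambda x_1+\m^2$. Every finite local ring other than a field can
be marked. Let $P=\Lambda[[X_1,\dots,X_d]]$, with maximal ideal $\n$. We count
marked rings up to isomorphisms of $\Lambda$-algebras preserving the generators.
Equivalently, we count the kernels $I$ of the maps $P\to A$, $X_i\mapsto x_i$.
Define
\[
\mu(A)=\dim_{\F_q}I/\n I.
\]
By a \emph{quotient} of a marked ring we always mean its quotient by an ideal
contained in $\m^2$. This is again a marked ring.

To see that some data determine a marked ring, it is enough to check that they
decide which polynomials in the $x_i$ vanish. We record two instances.
\begin{enumerate}[label=(D\arabic*)]
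\item\label{D1} A marked ring is determined by the $\Lambda$-module $\m$, its
elements $p,x_1,\dots,x_d$, and the $d$ endomorphisms of $\m$ given by
multiplication by the $x_i$.
\item\label{D2} A marked ring with $\m^3=0$ is determined by the $\F_q$-space
$\m^2$, the products $x_ix_j\in\m^2$, and the expression $p=\lambda x_1+z$ with
$\lambda\in T$ and $z\in\m^2$. Indeed, the equations $px_i=\lambda x_1x_i$ then
give the module structure of $\m$.
\end{enumerate}
In particular, there are at most $q$ marked rings of type $(d,0)$.

\subsection{Rings with $\m^3=0$}

\begin{lemma}\label{class}
Let $V=\F_p^d$, let $0\neq v\in V$, and let $H$ be the stabiliser of $v$ in
$\GL(V)$. Consider the isomorphism classes of local rings of type $(d,u)$ with
residue field $\F_p$ and $\m^3=0$.
\begin{enumerate}
\item Those with $p\notin\m^2$ correspond bijectively to the $H$-orbits on
$\G(d,u)$. The ring corresponding to $L$ has characteristic $p^3$ if and only if
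$v^2\notin L$. If the orbit of $L$ is regular, then the automorphism group of
the ring is elementary abelian of order $p^{(d-1)u}$.
\item The number with $p\in\m^2$ is at most $p^u$ times the number of
$\GL(V)$-orbits on $\G(d,u)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathfrak r$ be the maximal ideal of the regular local ring
$R=\Z_p[[X_2,\dots,X_d]]$. Identify $\mathfrak r/\mathfrak r^2$ with $V$ so that
$p$ corresponds to $v$. Then $\mathfrak r^2/\mathfrak r^3=S^2V$. The rings in
(i) are the rings $R/I$ with $\mathfrak r^3\subseteq I\subseteq\mathfrak r^2$
and $L=I/\mathfrak r^3\in\G(d,u)$, and $p^2\in I$ if and only if $v^2\in L$.

An isomorphism between two such rings fixes $p$, so it induces an element of $H$
carrying one subspace to the other. Conversely, every element of $H$ is induced
by an automorphism of $R$. If the orbit of $L$ is regular, then every
automorphism of $R/I$ acts trivially on $V$, and so has the form
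$x_i\mapsto x_i+z_i$ with $z_2,\dots,z_d\in\m^2$. All these substitutions are
automorphisms, since they act trivially on $S^2V$, and they compose by adding
the $z_i$. This proves (i).

By \ref{D2}, a ring in (ii) is determined by the kernel $L$ of the
multiplication map $S^2V\to\m^2$ and the element $p\in S^2V/L$. We may choose
the generators so that $L$ is a prescribed representative of its orbit, and (ii)
follows.
\end{proof}

\section{Techniques}\label{tech}

We begin with the bound on the number of relations. When $Y$ is empty it is a
weak form of a consequence of Macaulay's theorem \cite{Mac}. We give a direct
proof, which also works in mixed characteristic.

\begin{lemma}\label{rel}
Let $A$ be a marked ring of type $(d,u)$, let $Y$ be a set of $r$ of its
generators, and put $a=\ell(\m^2/Y\m)$, where $Y\m=\sum_{y\in Y}y\m$. Then every
quotient $Q$ of $A$ satisfies
\[
\mu(Q)\leq D+1+ru+3a^{3/2}.
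\]
\end{lemma}

\begin{proof}
Neither $u$ nor $a$ increases on passing to a quotient, so we may assume that
$Q=A=P/I$. Order the monomials in the $X_i$ first by their degree in the
variables corresponding to $Y$, and then lexicographically. This order is
compatible with multiplication and has least element $1$.

Let $B$ be any finite image of $P$ in which $p$ lies in the ideal generated by
the $X_i$. For a monomial $w$, let $B_{\geq w}$ and $B_{>w}$ be the
$\Lambda$-spans in $B$ of the monomials $\geq w$ and $>w$ respectively. These
are ideals. Their quotient is cyclic and is killed by all the $X_i$, hence by
$p$, so it has length $0$ or $1$. Call $w$ \emph{standard} for $B$ if the length
is $1$. Only finitely many monomials are non-zero in $B$, so there are exactly
$\ell(B)$ standard monomials. A multiple of a non-standard monomial is
non-standard.

Call a monomial a \emph{corner} if it is non-standard for $A$ and all its proper
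divisors are standard. For each corner $w$, choose an element of $I$ of the form
$w-f$, where $f$ is a $\Lambda$-combination of later monomials. Choose also an
element $p-f\in I$ with $f\in(X_1,\dots,X_d)$. Let $J$ be the ideal generated by
the chosen elements, and put $B=P/(J+\n I)$. Every monomial that is non-standard
for $A$ is non-standard for $B$. Hence $\ell(B)\leq\ell(A)$, and $I=J+\n I$. It
therefore suffices to show that there are at most $D+ru+3a^{3/2}$ corners.

The monomials $1,X_1,\dots,X_d$ are standard for $A$, so exactly $u$ standard
monomials have degree at least $2$. There are at most $D$ corners of degree $2$.
There are at most $ru$ corners of degree at least $3$ involving $Y$, since each
is the product of a variable in $Y$ and one of these $u$ monomials.

The monomials involving $Y$ come after all the others, and they span $YA$. As
$\ell(A/YA)=1+(d-r)+a$, the set $\mathcal S$ of standard monomials of degree at
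least $2$ not involving $Y$ has size $a$. Call a variable \emph{heavy} if it
divides more than $\sqrt a$ quadratic monomials in $\mathcal S$. There are at
most $2\sqrt a$ heavy variables.

Let $w$ be a corner of degree at least $3$ not involving $Y$. Then $w=Xw'$ with
$w'\in\mathcal S$, for any variable $X$ dividing $w$. So at most $2a^{3/2}$ such
corners involve a heavy variable. If $w$ involves none, fix a variable $X'$
dividing $w'$. Since $XX'\in\mathcal S$, there are at most $\sqrt a$ choices for
$X$ once $w'$ is given. This accounts for at most $a^{3/2}$ further corners.
\end{proof}

\begin{lemma}\label{chain}
Let $Q$ be a marked ring of type $(d,w)$. At most $q^{(u-w)M}$ marked rings of
type $(d,u)$ have $Q$ as a quotient and satisfy $\mu\leq M$ on all their
quotients. In particular, the number of marked rings of type $(d,u)$ is at most
\begin{equation}\label{crude}
q^{1+u(D+1+3u^{3/2})}.
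\end{equation}
\end{lemma}

\begin{proof}
The ideals of $Q$ and of such a ring are joined by a chain
$I_0\supset\dots\supset I_{u-w}$ of ideals of $P$ with factors of length $1$.
Each $I_{i+1}$ is the preimage of a hyperplane of $I_i/\n I_i$, so there are at
most $q^M$ choices at each step. For \eqref{crude}, take $w=0$ and apply Lemma
\ref{rel} with $Y$ empty.
\end{proof}

The first part of the next lemma goes back to \cite{Sims,KP}. The second part is
the source of our saving when the defect is positive.

\begin{lemma}\label{sub}
Let $A$ be a marked ring of type $(d,u)$, and let $1\leq k\leq d$. Suppose that
the products $x_hx_i$ with $h,i\leq k$ span $\m^2/\m^3$. Let $K$ be the
$\Lambda$-subalgebra generated by $x_1,\dots,x_k$, and let $Z_K$ be the ideal of
$A$ consisting of the elements of $\m^2$ killed by $x_1,\dots,x_k$.
\begin{enumerate}
\item $K$ is a marked ring of type $(k,u)$, its maximal ideal has square $\m^2$,
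and $Z(K)=Z_K$.
\item The marked ring $K$ and its $(k+1)(d-k)$ elements $px_j$ and $x_hx_j$, for
$h\leq k<j$, determine the products $x_ix_j$ with $i,j>k$ modulo $Z_K$.
\item The data in (ii) determine $A/Z_K$. Together with the products $x_ix_j$
for $i,j>k$, they determine $A$.
\end{enumerate}
\end{lemma}

\begin{proof}
In the associated graded ring, let $V$ be the part of degree one and let $U$ be
the span of $x_1,\dots,x_k$. We have $V^2=U^2$. If $V^i=U^i$ with $i\geq2$, then
$V^{i+1}=(VU)U^{i-1}=U^{i+1}$. So $\m^2$ is spanned over $\Lambda$ by the
monomials of degree at least $2$ in $x_1,\dots,x_k$. Since
$p\in\Lambda x_1+\m^2$, the maximal ideal of $K$ is
$\Lambda x_1+\dots+\Lambda x_k+\m^2$, and (i) follows.

For $j>k$, the elements $x_hx_j$ determine the product of $x_j$ with each of
these monomials, and hence with each element of $\m^2$. They therefore determine
$x_h(x_ix_j)=x_j(x_hx_i)$ for all $h\leq k<i,j$. This proves (ii).

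Every element of $A$ is uniquely the sum of an element of $K$ and a combination
of $x_{k+1},\dots,x_d$ with coefficients in $T$. Given the data in (ii) and the
products $x_ix_j$, we can reduce any polynomial in the generators to this form.
Since $Z_K$ is an ideal, the data in (ii) suffice to do so modulo $Z_K$. This
gives (iii).
\end{proof}

We shall choose the generators for Lemma \ref{sub} by two simple steps. Let $S$
be a set of generators. If the products of elements of $S$ do not span
$\m^2/\m^3$, then their span can be enlarged by adding at most two generators.
If the annihilator of $S$ in $\m^2$ is not $Z(A)$, then it can be made smaller
by adding one generator. Our sets will always contain $x_1$, so Lemma \ref{sub}
applies after renumbering $x_2,\dots,x_d$.

\section{Proof of Theorem \ref{main}, I: Regular orbits}\label{reg}

In this section $V=\F_q^d$. We prove the following estimate, and then use it to
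count the rings with $\m^3=0$.

\begin{theorem}\label{regular}
Let $d$ be sufficiently large and let $d/3\leq u\leq2d/3$. Write
$\mathrm{fix}(g)$ for the number of fixed points of $g\in\GL(V)$ on $\G(d,u)$.
Then
\[
\sum_{g\text{ non-scalar}}\mathrm{fix}(g)\leq q^{-d^2/5}\,|\G(d,u)|.
\]
\end{theorem}

For $g\in\GL(V)$, let $\nu(g)$ be the largest dimension of a subspace $U\leq V$
with $U\cap gU=0$. Thus $\nu(g)\geq1$ if $g$ is not scalar. Let $\gamma(g)$ be
the least codimension of an eigenspace of $g$ on $S^2V\otimes\overline{\F}_q$.

\begin{lemma}\label{eig}
If $\nu(g)\geq j$, then $\gamma(g)\geq j(d-2j)$. At most $q^{40d+1}$ elements
$g$ satisfy $\nu(g)\leq5$.
\end{lemma}

\begin{proof}
Let $\dim U=j$ and $U\cap gU=0$, and extend scalars to $\overline{\F}_q$. For
$x\in U$, $y\in V$ and a scalar $\lambda$, the elements $(g-\lambda)(xy)$ and
$(gx)(gy)$ have the same image in $S^2(V/U)$. These images span the product of
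$V/U$ with a $j$-dimensional subspace of $V/U$. This product has dimension at
least $j(d-2j)$, which proves the first claim.

Now work over $\F_q$, take $j=\nu(g)\leq5$, and put $W=U+gU$. By maximality,
$gx\in W+\langle x\rangle$ for every $x\notin W$. So on a complement $W'$ to
$W$, the map $W'\to V/W\cong W'$ induced by $g$ is a scalar $\lambda\in\F_q$.
Hence $(g-\lambda)W'\leq W$, and $g-\lambda$ has rank at most $2\dim W\leq20$.
There are at most $q^{40d}$ matrices of rank at most $20$, and $q$ choices for
$\lambda$.
\end{proof}

The next lemma uses the fact that codimensions are multiplied on passing to
several copies of a module; compare \cite[Lemma 3.7]{LS} and \cite[\S3]{Lee}.

\begin{lemma}\label{copies}
We have $\mathrm{fix}(g)\leq q^{-u(\gamma(g)-u)}|\G(d,u)|$.
\end{lemma}

\begin{proof}
Each fixed subspace is the kernel of $|\GL_u(q)|$ surjections
$\beta:S^2V\to\F_q^u$, and each of these satisfies $\beta g=h\beta$ for some
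$h\in\GL_u(q)$. For fixed $h$, this is a linear condition on $\beta$. To bound
the dimension of its solution space, extend scalars and put $h$ in triangular
form, with diagonal entries $\lambda_i$. Writing
$\beta=(\beta_1,\dots,\beta_u)$, we see that $\beta_i(g-\lambda_i)$ is
determined by $\beta_1,\dots,\beta_{i-1}$. So the dimension is at most
$u(D-\gamma(g))$. Summing over $h$ and dividing by $|\GL_u(q)|$ gives
$\mathrm{fix}(g)\leq q^{u(D-\gamma(g))}$. Now apply \eqref{gauss}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{regular}]
By Lemma \ref{eig}, every non-scalar $g$ satisfies
$u(\gamma(g)-u)\geq u(d-2-u)\geq 2d^2/9-2d$. If $\nu(g)\geq6$, then
$u(\gamma(g)-u)\geq (d/3)(16d/3-72)$. By Lemmas \ref{eig} and \ref{copies}, the
sum in the theorem is at most
\[
\left(q^{40d+1}\,q^{-2d^2/9+2d}+q^{d^2}\,q^{-16d^2/9+24d}\right)|\G(d,u)|,
\]
and the result follows.
\end{proof}

Under the same hypotheses, the orbit-counting lemma shows that the number of
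$\GL(V)$-orbits on $\G(d,u)$ is at most
\begin{equation}\label{orbits}
q\,|\G(d,u)|/|\GL(V)|\leq q^{u(D-u)-d^2+O(1)}.
\end{equation}

Given $n$, call $d$ \emph{central} if $|d-2n/3|\leq n/100$, and put
\[
E(d)=u(D-u)-d^2+d,\qquad\text{where } u=n-1-d.
\]

\begin{proposition}\label{cubezero}
Let $n$ be large and let $d$ be central. The number of local rings of order
$p^n$ with residue field $\F_p$, embedding dimension $d$ and $\m^3=0$ is
$(1+O(p^{-n/4}))\kappa_pp^{E(d)}$. All but a proportion $O(p^{-n/4})$ of them
satisfy (ii) and (iv) of Theorem \ref{main}.
\end{proposition}

\begin{proof}
We use Lemma \ref{class}. By \eqref{orbits}, at most $p^{E(d)-(d-u)+O(1)}$ of
the rings have $p\in\m^2$. These can be ignored, since $d-u>3n/10$.

Put $\rho=|\G(d,u)|/|H|$. As $|H|=p^{d^2-d}\prod_{i=1}^{d-1}(1-p^{-i})$, formula
\eqref{gauss} gives $\rho=(1+O(p^{-u}))\kappa_pp^{E(d)}$. The group $H$ contains
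no non-trivial scalar. So by Theorem \ref{regular} and the orbit-counting lemma,
the number of $H$-orbits exceeds $\rho$ by at most $p^{-d^2/5}\rho$. This excess
is the sum of $1-|H_L|^{-1}$ over orbit representatives $L$. Hence it is
non-negative, and at most $2p^{-d^2/5}\rho$ orbits are not regular.

Finally, a proportion at most $p^{-u}$ of the subspaces in $\G(d,u)$ contain
$v^2$, and these form at most $p^{-u}\rho$ regular orbits. As $u>n/4$, the
result follows.
\end{proof}

\section{Proof of Theorem \ref{main}, II: Marked rings of positive defect}
\label{pos}

By \eqref{gauss}, about $q^{u(D-u)}$ marked $\F_q$-algebras of type $(d,u)$ have
defect zero. We now show that far fewer marked rings have positive defect.

\begin{theorem}\label{defect}
There is an absolute constant $C_0$ such that the following holds for all $q$.
Let $u\geq1$, $d\geq C_0u^{3/4}$ and $\tau\in\{1,3\}$. Then the number of marked
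rings of type $(d,u)$ and defect at least $\tau$ is at most
$q^{u(D-u)-2\tau d^2/5}$.
\end{theorem}

Throughout this section $d/u^{3/4}$ is assumed to be sufficiently large. The
notation $o(\cdot)$ refers to the limit $d/u^{3/4}\to\infty$, uniformly in all
other parameters. In this limit $d\to\infty$ and $u^{3/2}=o(d^2)$, and each of
$u^2$, $ud$ and $u^3/d$ is $o(d^3)$.

For each marked ring $A$ of type $(d,u)$, fix a set $Y$ of generators as
follows. Start with the empty set. As long as some generator $x_i$ satisfies
$\ell((x_i\m+Y\m)/Y\m)\geq d/20$, add such a generator to $Y$. The process stops
with $|Y|\leq20u/d$. Put $a(A)=\ell(\m^2/Y\m)$.

Let $a\leq u$, and let $Q$ be a marked ring of type $(d,w)$. By Lemmas \ref{rel}
and \ref{chain}, the number of $A$ with $a(A)\leq a$ that have $Q$ as a quotient
is at most
\begin{equation}\label{lift}
q^{(u-w)D+u+20u^3/d+3ua^{3/2}}=q^{(u-w)D+o(d^3)+o(ad^2)}.
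\end{equation}
Here we have used $ua^{3/2}\leq au^{3/2}$.

\begin{proposition}\label{wild}
At most $q^{uD-d^3/4}$ marked rings $A$ of type $(d,u)$ satisfy $a(A)\geq d$.
The total number of marked rings of type $(d,u)$ is at most $q^{uD+o(d^3)}$.
\end{proposition}

\begin{proof}
Suppose that $a=a(A)\geq d$, and let $Q=A/Y\m$, which has type $(d,a)$. Its
maximal ideal $M$ has length $d+a\leq2a$. By the choice of $Y$, we have
$\ell(x_iM)<d/20$ for all $i$. We count the possibilities for $Q$ using
\ref{D1}.

There are at most $2^{2a}$ choices for the $\Lambda$-module $M$, and at most
$q^{2a(d+1)}$ for the elements $p,x_1,\dots,x_d$. The image of multiplication by
$x_i$ is generated by at most $d/20$ elements, so it can be chosen in at most
$q^{ad/10}$ ways. As $M$ is generated by at most $2a$ elements, there are then
at most $q^{ad/10}$ choices for the map. Hence there are at most
$q^{(1/5+o(1))ad^2}$ possibilities for $Q$.

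By \eqref{lift}, the number of $A$ with $a(A)=a$ is at most
$q^{uD-(3/10-o(1))ad^2}$. Summing over $a\geq d$ proves the first claim. For the
second, count the remaining rings by \eqref{lift}, with $w=0$ and
$a=\min\{d,u\}$.
\end{proof}

\begin{proposition}\label{large}
At most $q^{u(D-u)-d^3/40000}$ marked rings of type $(d,u)$ have defect at least
$d/1000$.
\end{proposition}

\begin{proof}
Since $u^2=o(d^3)$, it suffices to obtain the bound
$q^{uD-(1/32000-o(1))d^3}$. By Proposition \ref{wild}, we may assume that
$a(A)<d$. Let $e$ be the codimension in $\m^2/\m^3$ of the span of the products
$x_ix_j$ with $i,j\leq\lfloor d/4\rfloor$.

First suppose that $e\geq d/8$, and put $w=\ell(\m^2/\m^3)$. Choose a basis of
$\m^2/\m^3$ in which these products have their last $\lceil d/8\rceil$
coordinates equal to zero. By \ref{D2}, the number of possibilities for $A/\m^3$
is at most
\[
q^{wD-(d/8)D_{\lfloor d/4\rfloor}+w+1}=q^{wD-(1/256-o(1))d^3}.
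\]
Applying \eqref{lift} and summing over $w$, we obtain at most
$q^{uD-(1/256-o(1))d^3}$ marked rings.

Now suppose that $e<d/8$. Add at most $d/4$ generators to the first
$\lfloor d/4\rfloor$, so that their products span $\m^2/\m^3$. As the defect is
at least $d/1000$, we can add at most $\lceil d/1000\rceil$ more, so that their
annihilator in $\m^2$ has length at most $u-d/1000$. Enlarge this set to one of
size $k=\lfloor3d/4\rfloor$, and apply Lemma \ref{sub}.

There are at most $2^d$ choices for the set. By Proposition \ref{wild}, applied
to the type $(k,u)$, there are at most $q^{uD_k+o(d^3)}$ choices for $K$. There
are at most $q^{u(k+1)(d-k)}$ choices for the elements in Lemma \ref{sub}(ii).
Each of the remaining $D_{d-k}$ products then lies in a known coset of $Z_K$,
which has size at most $q^{u-d/1000}$. Since $D=D_k+k(d-k)+D_{d-k}$ and
$D_{d-k}\geq d^2/32$, the total is at most $q^{uD-(1/32000-o(1))d^3}$.
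\end{proof}

For small defect we cannot afford an error $o(d^3)$. Instead we show that there
are very few possibilities for $A/Z(A)$.

\begin{proposition}\label{small}
If $1\leq t<d/1000$, then at most $q^{u(D-u)-9td^2/20}$ marked rings of type
$(d,u)$ have defect $t$.
\end{proposition}

\begin{proof}
Let $A$ be such a ring, so that $t\leq u$, and put $Z=Z(A)$. For a subspace
$Z_1\leq Z$, define the ideal $Z_1^+=\{z\in\m^2:z\m\subseteq Z_1\}$, which
contains $Z$. If $z\in Z_1^+\setminus Z$, then some hyperplane of $Z_1$ does not
contain $z\m$. Replacing $Z_1$ by this hyperplane makes $Z_1^+$ smaller.
Starting from $Z_1=Z$, we reach in at most $t$ steps a subspace with $Z_1^+=Z$.
The marked ring $A'=A/Z_1$ then has type $(d,u')$ with $u'\leq2t$. It has defect
$t$, and $A'/Z(A')=A/Z$.

Choose $k=5t+1$ generators of $A'$, including $x_1$, which satisfy the
hypothesis of Lemma \ref{sub} and have $Z_K=Z(A')$. This is possible because the
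first condition needs at most $4t$ generators and the second at most $t$. There
are at most $d^{5t}$ choices for this set. As $D_k\leq21t^2$, the bound
\eqref{crude} gives at most $(2t+1)q^{63t^3}$ choices for $K$. There are at most
$q^{2t(k+1)d}\leq q^{14t^2d}$ choices for the elements in Lemma \ref{sub}(ii).
By Lemma \ref{sub}(iii), the number of possibilities for $A/Z$ is therefore at
most $q^{15t^2d}\leq q^{3td^2/200}$.

Now fix $A/Z=P/I'$, which has type $(d,t)$. By Lemma \ref{rel}, the space
$I'/\n I'$ has dimension at most $D+1+3t^{3/2}$. The ideal of $A$ is the
preimage of a subspace of codimension $u-t$ in this space. By \eqref{gauss},
there are at most $4q^{h}$ choices for it, where
\begin{align*}
h&=(u-t)(D-u+t+1+3t^{3/2})\\
&\leq u(D-u)-tD+6tu^{3/2}\leq u(D-u)-(\tfrac12-o(1))td^2.
\end{align*}
Multiplying the two bounds gives the result.
\end{proof}

Theorem \ref{defect} follows on summing the bounds of Proposition \ref{small}
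over $t\geq\tau$ and adding the bound of Proposition \ref{large}.

\section{Proof of Theorem \ref{main}, III: Isomorphism classes}\label{iso}

Theorem \ref{defect} counts marked rings, whereas the main term $p^{E(d)}$ has
been divided by a group of order about $p^{d^2}$. For defects $1$ and $2$ we
therefore need a second application of Theorem \ref{regular}.

\begin{proposition}\label{unmarked}
Let $n$ be large and let $d$ be central. There are $O(p^{E(d)-d^2/5})$
isomorphism classes of local rings of order $p^n$ with residue field $\F_p$,
embedding dimension $d$ and $\m^3\neq0$.
\end{proposition}

\begin{proof}
Theorem \ref{defect} with $\tau=3$ deals with the rings of defect at least $3$.
So let $A$ have defect $t\in\{1,2\}$, and put $s=u-t=\dim Z$ and $d'=d-5$.

Choose $y_1,y_2\in\m$ whose common annihilator in $\m^2$ is $Z$. The ideal
$J=\{x\in\m:y_1x,y_2x\in Z\}$ satisfies $\ell(\m/J)\leq2t\leq4$. If $x\in J$ and
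$z\in\m$, then $y_i(xz)=z(y_ix)=0$. Hence $J\m\subseteq Z$ and $J\m^2=0$. We may
mark $A$ so that $x_6,\dots,x_d\in J$, and so that $x_1=p$ if $p\notin\m^2$. The
subring $K$ generated by $Z$ and $x_1,\dots,x_5$ then contains $\m^2$, and
$|K/Z|=p^{6+t}$.

Choose a basis of $Z$. The products $x_ix_j$ with $i,j\geq6$ define a linear map
$\beta:S^2(\F_p^{d'})\to\F_p^s$. We can change the basis of $Z$, and replace
$x_6,\dots,x_d$ by integer combinations of them. So we may assume that $\beta$
belongs to a fixed set of orbit representatives for
$\GL_{d'}(p)\times\GL_s(p)$.

The orbits on maps of rank $s'$ correspond to the $\GL_{d'}(p)$-orbits on
$\G(d',s')$. We bound their number by \eqref{orbits} if $s'\geq s-2$. If
$s'\leq s-3$, we use the bound
$|\G(d',s')|\leq p^{s(D_{d'}-s)-3D_{d'}+O(n)}$. In total there are at most
\[
p^{s(D_{d'}-s)-d'^2+O(n)}
\]
possibilities for $\beta$.

Next, choose $z_1=1$ and $z_2,\dots,z_{6+t}\in K\cap\m$ lifting generators of
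the factors in a composition series of the additive group $K/Z$. Each element of
$K$ is uniquely a combination of the $z_i$ and the basis of $Z$, with
coefficients in $\{0,\dots,p-1\}$. The expressions for the boundedly many
elements $pz_i$, $z_iz_j$ and $x_1,\dots,x_5$ determine $K$ together with these
five generators and the basis of $Z$. There are $p^{O(n)}$ choices for them.

Finally, there are $p^{5d's}$ choices for the products $x_ix_j\in Z$ with
$i\leq5<j$. These data determine $A$, because for $j\geq6$ we have $x_j\m^2=0$,
while $px_j=x_1x_j$ if $x_1=p$ and $px_j=0$ otherwise. As $D=D_{d'}+5d'+15$, the
number of rings is at most
\[
p^{s(D-s)-d^2+O(n)}\leq p^{E(d)-D+O(n)}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We first count local rings of order $p^n$. By \eqref{crude}, at most
$p^{(n-d)d^2/2+O(n^{5/2})}$ of them have residue field $\F_p$ and embedding
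dimension $d$. On $[0,1]$, the function $(1-x)x^2/2$ takes its maximum $2/27$
only at $x=2/3$. So the non-central $d$ contribute at most
$p^{(2/27-\delta)n^3}$, for some absolute $\delta>0$. A ring with residue field
of order $q=p^f$, $f\geq2$, has length $n/f$. By \eqref{crude} again, these
rings contribute at most $p^{n^3/54+O(n^{5/2})}$. Both contributions are
negligible compared with $p^{E-n/4}$.

By Propositions \ref{cubezero} and \ref{unmarked}, each central $d$ contributes
$(1+O(p^{-n/4}))\kappa_pp^{E(d)}$ rings, of which all but a proportion
$O(p^{-n/4})$ satisfy (i), (ii) and (iv). With $j=2(n-1)-3d$, we compute
\[
E(d+1)-E(d)=4+\tfrac12(d+3)(j-4).
\]
This equals $4$ if $j=4$. For any other central $d$, it has the sign of $j-4$
and absolute value at least $n/4$. So $E(d)$ is largest when $j\in\{1,2,3\}$.
The only other term that matters is the one with $j=4$. It occurs when
$3\mid n$, and it is smaller than the largest by the factor $p^{-4}$. Evaluating
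$E(d)$ gives Table \ref{tab}. This proves the theorem for local rings.

Put $g(x)=2x^2/27-2x/3$, so that $E=ng(n)+O(n)$. By what we have proved, and by
\eqref{crude} for bounded $m$, there are at most $p^{mg(m)+O(m)}$ local rings of
order $p^m$ for every $m\geq1$. A non-local ring of order $p^n$ is a product of
local rings of orders $p^{n_i}$, where $\sum n_i=n$ and each $n_i\leq n-1$. As
$g$ is convex and $n$ is large,
\[
g(n_i)\leq g(n-1)=g(n)-4n/27+O(1).
\]
There are at most $2^n$ partitions of $n$, so there are at most
$p^{E-4n^2/27+O(n)}$ non-local rings. This completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{eight}]
Let $n=\lfloor\log_2x\rfloor$, which we may assume is large. If $M\leq x$ and
$M\neq2^n$, then every exponent in the prime factorisation of $M$ is at most
$n-1$. Since $c(p^m)\leq(p^m)^{g(m)+O(1)}$ for all $p$ and $m$, we obtain
\[
\log_2c(M)\leq(n+1)\bigl(g(n-1)+O(1)\bigr)=ng(n)-2n^2/27+O(n).
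\]
So these orders together contribute at most $2^{-2n^2/27+O(n)}c(2^n)$ rings. Now
apply Theorem \ref{main} with $p=2$.
\end{proof}

\section{Hilbert schemes of points}\label{geo}

In this section we prove Theorem \ref{hilb} and Corollary \ref{Bn}. Dimensions
are taken over a fixed algebraically closed field, and the type of a local
algebra is defined as before.

Let $\HH(d,u)$ parametrise the ideals of codimension $u$ in $(X_1,\dots,X_d)^2$
that contain $(X_1,\dots,X_d)^{u+2}$. It is a closed subscheme of a Grassmannian
over $\Z$, and for $d\geq1$ its $\F_q$-points give distinct marked rings of type
$(d,u)$. The locus where $\m^3=0$ is closed, and for $u\leq D$ it is a
Grassmannian of dimension $u(D-u)$.

Suppose that a scheme of finite type over $\Z$ has at most $q^h$ points over
every finite field $\F_q$. By the Lang--Weil estimate \cite{LW}, a geometrically
irreducible variety of dimension $e$ over a finite field has $(1+o(1))q^e$
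points over large extensions $\F_q$. So the fibres of our scheme in positive
characteristic have dimension at most $h$. The same holds in characteristic
zero, since the generic fibre has the same dimension as all but finitely many of
the other fibres. Thus \eqref{crude} gives
\begin{equation}\label{dimcrude}
\dim\HH(d,u)\leq1+u(D+1+3u^{3/2}),
\end{equation}
and Theorem \ref{defect} with $\tau=1$ gives the following.

\begin{proposition}\label{punctual}
If $u\geq1$ and $d\geq C_0u^{3/4}$, then the locus in $\HH(d,u)$ where
$\m^3\neq0$ has dimension at most $u(D-u)-2d^2/5$. In particular,
$\dim\HH(d,u)=u(D-u)$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{hilb}]
Write $d_0,u_0$ for the values of $d,u$ in the statement. By increasing $C$, we
may make $d_0/n^{3/4}$ as large as we wish.

Consider the subschemes of $\A^N$ that are supported at one point and have type
$(d,u)$. After translating the point to the origin, some $d$ of the coordinates
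give a basis of $\m/\m^2$. These define a point of $\HH(d,u)$, and the other
$N-d$ coordinates are arbitrary elements of $\m$. So this locus has dimension
\[
N+(N-d)(d+u)+\dim\HH(d,u)=N(1+d+u)+\Gamma(d,u),
\]
where $\Gamma(d,u)=\dim\HH(d,u)-d(d+u)$. Hence the locus in $\Hilb^n(\A^N)$ with
local factors of types $(d_i,u_i)$ has dimension $Nn+\sum_i\Gamma(d_i,u_i)$.

Put $F(d,u)=u(D-u)-d(d+u)$ and $F_0=F(d_0,u_0)$. We claim that if $d\leq N$ and
$1+d+u\leq n$, then
\begin{equation}\label{ratio}
\frac{\Gamma(d,u)}{1+d+u}\leq\frac{F_0}{n},
\end{equation}
with equality if and only if $(d,u)=(d_0,u_0)$.

Since $u_0\geq(n-1)/3$, we have $F_0\geq(n-1)d_0^2/6-2n^2>nd_0^2/7$. If
$d\leq d_0/2$, then \eqref{dimcrude} bounds the left side of \eqref{ratio} by
$D+2+3n^{3/2}<d_0^2/7$. So suppose that $d>d_0/2$. Then $\Gamma(d,u)=F(d,u)$, by
Proposition \ref{punctual} if $u\geq1$ and trivially if $u=0$. As $d^3>4n^2$, we
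have
\[
F(d,u+1)-F(d,u)=D-2u-1-d\geq D-2n>D-\frac{dD}{n}\geq\frac{F(d,u)}{1+d+u}.
\]
So the left side of \eqref{ratio} increases strictly with $u$, and we may assume
that $u=n-1-d$. With $j=2(n-1)-3d$, we then have
\[
F(d+1,u-1)-F(d,u)=1+\tfrac12(d+2)(j-3).
\]
This is positive if $d+1\leq2(n-1)/3$ and negative otherwise. The unique maximum
subject to $d\leq N$ is therefore at $d=d_0$, and the claim follows.

Summing \eqref{ratio} over the local factors, with weights $1+d_i+u_i$, shows
that $\dim\Hilb^n(\A^N)=Nn+F_0$. This is the stated formula. It also shows, with
Proposition \ref{punctual}, that the complement of the locus $\Sigma$ of local
algebras with Hilbert function $(1,d_0,u_0)$ has smaller dimension. Finally,
$\Sigma$ is the union of the translates, under the affine group of $\A^N$, of a
vector bundle over a Grassmannian. It is therefore irreducible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Bn}]
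Take $N=n$. Consider the space of $n$-dimensional algebras equipped with both an
ordered basis and an $N$-tuple of generators. It is a $\GL_n$-torsor over
$\Hilb^n(\A^N)$. It is also an open subset of $\mathfrak{B}_n\times\A^{nN}$ that
maps onto $\mathfrak{B}_n$. So the components of $\mathfrak{B}_n$ correspond to
those of $\Hilb^n(\A^N)$, and as $nN=n^2$, corresponding components have equal
dimension. The result follows on substituting $N=n$ and
$d=\lfloor2(n-1)/3\rfloor$ in Theorem \ref{hilb}.
\end{proof}

\end{document}
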